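\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\theoremstyle{definition}
\newtheorem{notas}[teor]{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\mI}{\mathcal I}
\newcommand{\mR}{\mathcal R}
\newcommand{\mV}{\mathcal V}
\newcommand{\ep}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\wt}{\omega{\cdot}t}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\lsm}{\left[\begin{smallmatrix}}
\newcommand{\rsm}{\end{smallmatrix}\right]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Cantor bifurcation sets for quasiperiodic Riccati equations]
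{Cantor bifurcation sets for Riccati ordinary differential equations and
monotone cocycles with analytic quasiperiodic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectrum of a quasiperiodic Schr\"odinger operator on the line is the set of
parameters at which a Riccati equation has no attractor-repeller pair, so the
question of its Cantor structure also belongs to nonautonomous bifurcation
theory. This paper proves that structure in the regime of positive Lyapunov
exponent, for every analytic potential with two incommensurate frequencies and
with no arithmetic condition. It follows from a theorem on arbitrary monotone
analytic families of $\SL(2,\R)$ cocycles over an irrational rotation: the
acceleration equals the absolute value of the degree on an open and dense set of
parameters. The conclusions are applied to Jacobi and CMV operators, to a
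quasiperiodic version of the theorems of Borg and Hochstadt, and to trigonometric
polynomial potentials of any size.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
It has been known since the early 1980s that the bands which form the spectrum of
a periodic Schr\"odinger operator may break into a Cantor set when the potential
is only almost periodic: see Moser \cite{mose}. To decide whether this happens
for a given potential and given frequencies is much harder. For the almost
Mathieu operator this was the Ten Martini Problem, solved by Avila and
Jitomirskaya \cite{avji} after the work of Puig \cite{puig} and many others.

For a differential operator, the question can be posed in terms of bifurcations.
Let $\wt:=\w+t\,(\nu_1,\nu_2)$ be a linear flow on $\T^2=\R^2/\Z^2$ with
$\nu_1>0$ and $\nu_2/\nu_1$ irrational, and let $V\colon\T^2\to\R$ be analytic.
The change $x=\psi'/\psi$ takes $-\psi''+V(\wt)\,\psi=\ep\,\psi$ to
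\begin{equation}\label{eq:intro}
 x'=-x^2+V(\wt)-\ep\,,\qquad\w\in\T^2,
\end{equation}
which induces a skew-product flow whose fiber is the real projective line. By a
theorem of Johnson \cite{john}, the spectrum $\Sigma$ is the set of values of
$\ep$ for which this flow has no attractor-repeller pair of hyperbolic copies of
the base (continuous invariant graphs). If $\ep\in\Sigma$ and the Lyapunov
exponent is positive, the pair is replaced by two discontinuous graphs, one of
which is a strange nonchaotic attractor. Can this situation persist on a whole
interval of parameters? This is the supercritical Ten Martini Problem in
continuous time. The condition on the exponent is needed, because of the
existence of finite-gap potentials.

Cantor spectrum for differential operators is known in generic situations: see
Eliasson \cite{elia} and Fabbri et al.~\cite{fajp}. The results for a fixed
potential with positive exponent concern the difference operator
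$\psi_{n+1}+\psi_{n-1}+v(\theta+n\alpha)\,\psi_n$ with $v$ analytic. Goldstein
and Schlag \cite{gosc} deal with almost every $\alpha$, and Han et
al.~\cite{hasy} with a fixed Diophantine one. Ge, Jitomirskaya and You reach
every irrational $\alpha$: first for the operators which they call of type~I, by
means of Aubry duality \cite{gjy1,gjy2}, and very recently in the whole region of
positive exponent \cite{gjy3}. This last theorem is the closest one to ours. As
far as we know, the problem has remained open for \eqref{eq:intro}, as well as
for general linear Hamiltonian systems in the plane and for general Jacobi and
CMV operators.

We solve it in all these cases at once. We consider any analytic family $A_\ep$
of $\SL(2,\R)$ cocycles over an irrational rotation of the circle which is
monotone in $\ep$, in any homotopy class. In short, we prove the following facts.
\begin{itemize}[leftmargin=10pt]
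\item[-] The acceleration of $A_\ep$, in the sense of Avila \cite{avil}, equals
the absolute value of its degree for an open and dense set of values of $\ep$
(Theorem \ref{th:main}).
\item[-] If the degree is zero, the nonhyperbolic parameters form a Cantor set
wherever the exponent is positive (Theorem \ref{th:cantor}). This applies to
\eqref{eq:intro}, to more general Riccati equations, and to Jacobi and CMV
operators. The particular case of the discrete Schr\"odinger operator is due to
\cite{gjy3}.
\item[-] If the spectrum associated to \eqref{eq:intro} is a half-line, then $V$
is constant; and there are infinitely many gaps whenever $V$ is a nonconstant
trigonometric polynomial (Theorem \ref{th:schr}). Nothing is assumed here on the
exponent.
\item[-] For the discrete Schr\"odinger operator given by any trigonometric
polynomial of degree $m\ge1$, the boundary of the spectrum carries at least a
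fraction $1/m$ of the density of states (Theorem \ref{th:trig}). For $m\ge2$ we
do not decide whether the whole spectrum is always a Cantor set.
\end{itemize}

Our argument bears some resemblance to the method by which Elia, Fabbri and N\'u\~nez \cite{elfn}
obtain the bifurcation diagrams of a family of cubic equations, in which
complicated minimal sets turn out not to persist. They find barriers that the
parametric term forces all the solutions to cross in the same sense. These trap
hyperbolic copies of the base, which are continued in the parameter and
recognized by their Lyapunov exponents, when necessary by comparison with an
auxiliary equation having an attractor-repeller pair. Inside $\Sigma$ there is no
real barrier. But the real line itself is one when $\ep$ is not real, as is
familiar from Johnson and Moser \cite{jomo} and Avila and Krikorian \cite{avkr}.
As auxiliary equation we take the one obtained by an imaginary shift of the
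phase, whose hyperbolicity is ensured by \cite{avil}.

We then compare the two attractor-repeller pairs. If the theorem failed on an
interval, the averages of any real linear expression in the two corresponding
projectors would have the same real part there. This is an analogue of Kotani's
theorem \cite{kota}, and it plays the role that a Kotani theory for the dual
operator plays in \cite{gjy1}; we derive it from the Schwarz lemma in two
variables. Since the projectors have rank one, the property passes to the squares
of the averages, and this contradicts Hopf's lemma. The use of the rank is an
averaged form of Puig's appeal to the simplicity of the eigenvalues \cite{puig}.
Neither duality nor localization is required.

The paper is organized as follows. Section \ref{sec:prel} collects the facts on
hyperbolicity and acceleration that we use, together with two properties of
holomorphic functions. Section \ref{sec:results} contains the main theorems and
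their translation to Riccati equations. The spectral consequences are drawn in
Section \ref{sec:appl}.

\section{Some preliminary results}\label{sec:prel}
We write $\T:=\R/\Z$ and fix an irrational number $\alpha$. Vectors of $\C^2$
carry the Euclidean norm, and matrices the operator norm.

\subsection{Hyperbolic cocycles and Lyapunov exponents}
A continuous map $B\colon\T\to\SL(2,\C)$, or {\em cocycle}, defines the
skew-product $(\theta,\xi)\mapsto(\theta+\alpha,B(\theta)\,\xi)$. Its iterates
and its {\em Lyapunov exponent\/} are
\[
 B^{(n)}(\theta):=B(\theta+(n-1)\alpha)\cdots B(\theta)\,,\qquad
 L(B):=\lim_{n\to\infty}\frac1n\int_\T\log\|B^{(n)}(\theta)\|\,d\theta\ge0\,.
\]
We say that $B$ is {\em hyperbolic\/} (meaning uniformly hyperbolic) if there are
a continuous family of rank one projectors $P(\theta)$ and constants $C,\gamma>0$
such that
\begin{equation}\label{eq:hyp}
 P(\theta+\alpha)\,B(\theta)=B(\theta)\,P(\theta)\qquad\text{and}\qquad
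 \|B^{(n)}(\theta)\,(I-P(\theta))\|\le C\,e^{-\gamma n}
\end{equation}
for all $\theta\in\T$ and $n\ge0$. Taking the adjugate of a $2\times2$ matrix
preserves the norm, reverses products, and sends $I-P$ to $P$. Hence
\begin{equation}\label{eq:adj}
 \|P(\theta)\,B^{(n)}(\theta)^{-1}\|=\|B^{(n)}(\theta)\,(I-P(\theta))\|\,,
\end{equation}
so that \eqref{eq:hyp} is the usual exponential dichotomy. In particular, $P$ is
unique and $L(B)>0$. The range and the kernel of $P$ are the attractive and the
repulsive hyperbolic copies of the base for the action of $B$ on the complex
projective line.

Complex line bundles over $\T$ are trivial, so the range of $P(\theta)$ is
spanned by a continuous vector $u(\theta)\ne0$. We define the {\em multiplier\/}
$\mu$ by $B(\theta)\,u(\theta)=\mu(\theta)\,u(\theta+\alpha)$. Then
$L(B)=\int_\T\log|\mu|\,d\theta$, and the winding number of $\mu$ does not depend
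on the choice of $u$.

\begin{prop}\label{prop:robust}
Let $B_\lambda$ be a jointly continuous family of cocycles, holomorphic in
$\lambda=(\lambda_1,\ldots,\lambda_r)$, and let $B_{\lambda_0}$ be hyperbolic.
Then, for $\lambda$ close to $\lambda_0$,
\begin{itemize}[leftmargin=20pt]
\item[\rm(i)] $B_\lambda$ is hyperbolic with uniform constants, its projector
$P_\lambda(\theta)$ is jointly continuous and holomorphic in $\lambda$, and the
winding number of its multiplier is constant.
\item[\rm(ii)] $L(B_\lambda)$ is pluriharmonic, and
$2\,\partial L(B_\lambda)=\int_\T\tr(P_\lambda B_\lambda^{-1}\partial B_\lambda)
\,d\theta$ for each complex derivative $\partial=\partial/\partial\lambda_j$.
\end{itemize}
In addition,
\begin{itemize}[leftmargin=20pt]
\item[\rm(iii)] if $B$ is analytic and hyperbolic, then $y\mapsto L(B(\cdot+iy))$
is affine near $0$, and its slope is $-2\pi$ times the winding number of the
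multiplier.
\end{itemize}
\end{prop}
\begin{proof}
Assertion (i) is the classical robustness of exponential dichotomies: see, e.g.,
\cite[Section 1]{avil}. We can take $u=P_\lambda u_0$ for a suitable vector
trigonometric polynomial $u_0$. Then $\mu$ is holomorphic in $\lambda$ and does
not vanish, so that $L$ is pluriharmonic. Let us write $P=u\,l$, where $l$ is a
row vector with $l\,u=1$. We differentiate $B\,u=\mu\,u(\cdot+\alpha)$ and
multiply by $l\,B^{-1}=\mu^{-1}\,l(\cdot+\alpha)$ to get
\[
 \tr(PB^{-1}\partial B)+l\,\partial u
 =\partial\mu/\mu+(l\,\partial u)(\cdot+\alpha)\,.
\]
Integration proves (ii). In the case of $B_\lambda=B(\cdot+\lambda)$, we see that
$\mu$ can be taken holomorphic and without zeros on a strip around $\T$, which
yields (iii).
\end{proof}

\subsection{Acceleration and monotone families}\label{subsec:mono}
The {\em acceleration\/} of an analytic cocycle $B$ is the right derivative of
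$y\mapsto L(B(\cdot+iy))/(2\pi)$ at $y=0$. The next result is taken from Avila
\cite[Section 1]{avil}; the continuity of $L$ is proved in \cite{boji,jiks}.

\begin{teor}\label{th:avila}
Let $B$ be a cocycle with a holomorphic extension to the strip $|\im z|<\delta$.
Then,
\begin{itemize}[leftmargin=20pt]
\item[\rm(i)] the map $y\mapsto L(B(\cdot+iy))$ is convex and piecewise affine on
$(-\delta,\delta)$, with slopes in $2\pi\Z$.
\item[\rm(ii)] If this map is positive and affine near $y_0$, then
$B(\cdot+iy_0)$ is hyperbolic.
\item[\rm(iii)] The exponent is continuous and the acceleration is upper
semicontinuous with respect to the uniform convergence of $B$ on a strip.
\end{itemize}
\end{teor}

Let $\mI\subseteq\R$ be an open interval. A {\em monotone family\/} is a real
analytic map $\mI\times\T\to\SL(2,\R)$, $(\ep,\theta)\mapsto A_\ep(\theta)$, such
that $X_\ep:=A_\ep^{-1}\partial_\ep A_\ep$ satisfies
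\begin{equation}\label{eq:mono}
 \det\big(\xi,X_\ep(\theta)\,\xi\big)>0\qquad
 \text{for all $\ep\in\mI$, $\theta\in\T$ and $\xi\in\R^2\setminus\{0\}$}\,.
\end{equation}
That is, $A_\ep(\theta)\,\xi$ turns counterclockwise as $\ep$ increases. Its
{\em degree\/} $d$ is the winding number of the first column of $A_\ep(\theta)$
as $\theta$ runs over $\T$. The family extends holomorphically to a complex
neighborhood of $\mI\times\T$. We write
\[
 L(\ep,y):=L(A_\ep(\cdot+iy))\,,\qquad
 \Sigma:=\{\ep\in\mI\,|\;A_\ep\text{ is not hyperbolic}\}\,,
\]
and call $\kappa(\ep)$ the acceleration of $A_\ep$. The set $\Sigma$ is closed in
$\mI$. Since $A_{\bar\ep}(\bar z)$ is the complex conjugate of $A_\ep(z)$, one
of the cocycles $A_\ep$ and $A_{\bar\ep}$ is hyperbolic if the other one is, with
conjugate projectors, and
\begin{equation}\label{eq:sym}
 L(\bar\ep,y)=L(\ep,-y)\,.
\end{equation}

\subsection{Two properties of holomorphic functions}
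For an open disk $D\subset\C$ centered on $\R$, we call
$D^+:=\{\ep\in D\,|\;\im\ep>0\}$. We represent by $\mR(D)$ the real vector space
of the holomorphic functions $F$ on $D^+$ such that $\re F$ tends to $0$ at each
point of $D\cap\R$. By the reflection principle, such an $F$ extends
holomorphically to $D$, with $F(\bar\ep)=-\overline{F(\ep)}$.

\begin{prop}\label{prop:normal}
Assume that $F_n\in\mR(D)$ and $|F_n(\ep)|\le C\,(\im\ep)^{-3}$ on $D^+$ for all
$n$. Then the extensions are uniformly bounded on each compact subset of $D$. If,
in addition, $(F_n)$ converges pointwise on $D^+$, its limit belongs to $\mR(D)$.
\end{prop}
\begin{proof}
We assume that $D$ is centered at $0$, and take $r>0$ less than its radius. If
$|\ep|=r$, then $|\ep^2-r^2|=2r\,|\im\ep|$. Hence
$|(\ep^2-r^2)^3F_n(\ep)|\le8r^3C$ on this circle, and so inside it. This proves
the first assertion, and Vitali's theorem proves the second one.
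\end{proof}

For $e\in\R$, $\rho>0$ and $K\ge1$, we define
\[
 \mV(e,\rho,K):=\{(\ep,s)\in\C^2\,|\;|\ep-e|<\rho,\ |s|<\rho,\
 \im\ep>K\,|\im s|\}\,.
\]

\begin{prop}\label{prop:schwarz}
Let $\Phi\ge0$ be pluriharmonic on $\mV(e,\rho,K)$, and assume that $\Phi(\ep,0)$
tends to $0$ at each point of $(e-\rho,e+\rho)$. Then $\re\partial_s\Phi(\ep,0)$
tends to $0$ as $\ep\to e$ with $\im\ep>0$.
\end{prop}
\begin{proof}
By reflection, $\Phi(\ep,0)=b(\ep)\im\ep$ for a continuous map $b$ on the disk
$|\ep-e|<\rho$. We take $\ep_j=e_j+i\eta_j\to e$ with $\eta_j>0$, call $\HH$ the
upper half-plane, and define
\[
 \Phi_j(z_1,z_2):=\frac1{\eta_j}\,
 \Phi\Big(e_j+\eta_j\,\frac{z_1+z_2}2\,,\;\eta_j\,\frac{z_1-z_2}{2K}\Big)\,.
\]
These maps are nonnegative and pluriharmonic near any given compact subset of
$\HH^2$ if $j$ is large, and $\Phi_j(z,z)\to b(e)\im z$. By Harnack's inequality,
a subsequence converges, together with its derivatives, to a pluriharmonic map
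$\im f\ge0$, with $f$ holomorphic on $\HH^2$. Let $f_1$ and $f_2$ be the partial
derivatives of $f$ at $(i,i)$. Since $\im f(z,z)=b(e)\im z$, we have
$f_1+f_2=b(e)$.

Let $m_1$ and $m_2$ be automorphisms of $\HH$ fixing $i$. The Schwarz--Pick lemma
for $z\mapsto f(m_1(z),m_2(z))$ gives
$|f_1\,m_1'(i)+f_2\,m_2'(i)|\le\im f(i,i)=b(e)$. As $m_1'(i)$ and $m_2'(i)$ are
arbitrary numbers of modulus one, $|f_1|+|f_2|\le b(e)=f_1+f_2$. Therefore $f_1$
and $f_2$ are real and, along the subsequence,
\[
 2\re\partial_s\Phi(\ep_j,0)
 =K\Big(\frac{\partial\Phi_j}{\partial\re z_1}
 -\frac{\partial\Phi_j}{\partial\re z_2}\Big)(i,i)
 \longrightarrow K\im(f_1-f_2)=0\,.
\]
Since the initial sequence was arbitrary, this proves the assertion.
\end{proof}

\section{The bifurcation set of a monotone family}\label{sec:results}
Let $A_\ep$ be a monotone family of degree $d$, with the notation of Section
\ref{subsec:mono}. Our first result constructs the attractor-repeller pair for
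nonreal $\ep$. It includes a second parameter $s$, which will allow us to test
the projector against an arbitrary matrix $W$.

\begin{prop}\label{prop:barrier}
Let $e\in\mI$, let $W_\ep(\theta)$ be a real matrix with zero trace, analytic in
$(\ep,\theta)$ for $\ep$ near $e$ and $\theta\in\T$, and define
$A_{\ep,s}:=A_\ep\exp(s\,W_\ep)$. Then, there exist $\rho,c>0$ and $K\ge1$ such
that, if $(\ep,s)\in\mV(e,\rho,K)$ and $\eta:=\im\ep$,
\begin{itemize}[leftmargin=20pt]
\item[\rm(i)] $B:=A_{\ep,s}$ is hyperbolic, and its projector satisfies
\begin{equation}\label{eq:bounds}
 \|P\|\le\frac2{c\,\eta}\qquad\text{and}\qquad
 \|B^{(n)}(I-P)\|^2\le\frac{2\,(1-2c\,\eta)^n}{(c\,\eta)^3}\quad
 \text{for $n\ge0$}\,.
\end{equation}
\item[\rm(ii)] The maps $L(\ep,\cdot)$ and $L(\bar\ep,\cdot)$ are affine near
$0$, with slopes $2\pi d$ and $-2\pi d$.
\end{itemize}
In particular, $\kappa(e)\ge|d|$.
\end{prop}
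\begin{proof}
(i) For $\xi=a+ib$ with $a,b\in\R^2$, we define
$Q(\xi):=\det(a,b)=\im(\bar\xi_1\xi_2)$. This Hermitian form is invariant under
$\SL(2,\R)$, and $|Q(\xi)|\le|\xi|^2/2$. The barrier $Q=0$ is the real projective
line, which splits the complex one into the disks $Q>0$ and $Q<0$.

Let $B_0$ be the real cocycle corresponding to $(\re\ep,\re s)$. As
$|\im s|<\eta$, Taylor's formula gives $B_0^{-1}B=I+iY+O(\eta^2)$ for the real
matrix
\[
 Y:=\eta\,B_0^{-1}\,(\partial_\ep A_{\ep,s})|_{(\re\ep,\re s)}
 +(\im s)\,W_{\re\ep}\,.
\]
By \eqref{eq:mono}, there exists $c>0$ such that $\det(a,Ya)\ge2c\,\eta\,|a|^2$
for all $a\in\R^2$ if $\rho$ is small and $K$ is large. In addition,
\[
 Q((I+iY)\,\xi)=\det(a-Yb,\,b+Ya)
 =Q(\xi)+\det(a,Ya)+\det(b,Yb)+O(\eta^2|\xi|^2)\,.
\]
So, reducing $\rho$ if needed, we have $2c\,\eta<1$ and
\begin{equation}\label{eq:Q}
 Q(B(\theta)\,\xi)\ge Q(\xi)+c\,\eta\,|\xi|^2\qquad
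 \text{for all $\theta\in\T$ and $\xi\in\C^2$}.
\end{equation}
Hence $B(\theta)$ sends the disk $Q>0$ into a compact subset of it independent of
$\theta$, and so it contracts its Poincar\'e metric uniformly. The contraction
principle provides a continuous invariant family of lines $U(\theta)$ in this
disk. The same argument for $B^{-1}$ provides another one, $S(\theta)$, in the
disk $Q<0$. Let $P$ be the projector onto $U$ along $S$.

If $\sigma\in S(\theta)$, then $Q(B\sigma)\le0$, and \eqref{eq:Q} yields
$c\,\eta\,|\sigma|^2\le|Q(\sigma)|$ and $|Q(B\sigma)|\le(1-2c\,\eta)\,|Q(\sigma)|$.
Therefore,
\[
 c\,\eta\,|B^{(n)}\sigma|^2\le|Q(B^{(n)}\sigma)|
 \le(1-2c\,\eta)^n\,|\sigma|^2/2\,.
\]
Now we take $|\xi|=1$ and $\sigma:=(I-P)\,\xi$. Then
$0\le Q(\xi-\sigma)\le1/2+|\sigma|-c\,\eta\,|\sigma|^2$, which implies
$|\sigma|\le2/(c\,\eta)$. These inequalities and \eqref{eq:adj} for $n=0$ prove
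\eqref{eq:bounds}, and hence the hyperbolicity.
\smallskip\par
(ii) We take $s=0$. The linear form $l(\xi):=\xi_1-i\xi_2$ satisfies
$|l(\xi)|^2=|\xi|^2+2Q(\xi)$. So it does not vanish at nonzero vectors with
$Q\ge0$, and
\[
 \mathcal C:=\{\xi\,|\;l(\xi)=1,\ Q(\xi)\ge0\}=\{\xi\,|\;l(\xi)=1,\ |\xi|\le1\}
\]
is a convex set containing $(1,0)$. We choose $u(\theta)\in U(\theta)\cap
\mathcal C$, so that the multiplier is $l(A_\ep\,u)$. Let us move $u$ to $(1,0)$
and $\ep$ to $\re\ep$ along segments. By \eqref{eq:Q}, $l(A_\ep\,u)$ does not
vanish during this homotopy, at the end of which its winding number is $-d$.
Proposition \ref{prop:robust}(iii) and \eqref{eq:sym} prove (ii). The last
assertion follows from (ii) and Theorem \ref{th:avila}(iii), letting $\ep\to e$.
\end{proof}

The second pair comes from the auxiliary cocycle $A_\ep(\cdot+iy_0)$. Its
exponent was used in \cite{avil} to prove the stratified analyticity of $L$.

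\begin{prop}\label{prop:phi}
Assume that $e\in\mI$ and $k:=\kappa(e)>|d|$. Then, there exists $y_0>0$ such
that, for any small enough disk $D$ centered at $e$,
\begin{itemize}[leftmargin=20pt]
\item[\rm(i)] $A_\ep(z)$ is holomorphic near $\overline D\times\{|\im z|\le y_0\}$,
the cocycles $A_\ep(\cdot+iy_0)$ are hyperbolic with uniform constants for
$\ep\in D$, and $L(\ep,\cdot)$ has slope $2\pi k$ near $y_0$.
\item[\rm(ii)] The map $\phi(\ep):=L(\ep,0)-L(\ep,y_0)+2\pi k\,y_0$ is continuous
and nonnegative on $D$, it is harmonic and strictly positive on $D\setminus\R$,
and it vanishes at the points $\ep\in D\cap\R$ with $\kappa(\ep)\ge k$.
\end{itemize}
\end{prop}
\begin{proof}
(i) By Theorem \ref{th:avila}(i), $L(e,y)=L(e,0)+2\pi k\,y$ on $[0,2y_0]$ for a
small $y_0>0$. Since $k\ge1$, Theorem \ref{th:avila}(ii) shows that
$A_e(\cdot+iy_0)$ is hyperbolic, and Proposition \ref{prop:robust} proves (i).
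\smallskip\par
(ii) Theorem \ref{th:avila}(iii) gives the continuity, and Propositions
\ref{prop:barrier}(i) and \ref{prop:robust}(ii) the harmonicity. We write
\begin{equation}\label{eq:phi}
 \phi(\ep)=\int_0^{y_0}\big(2\pi k-\partial_yL(\ep,y)\big)\,dy\,.
\end{equation}
The integrand is nonnegative, by convexity. If $\ep\notin\R$, its value near
$y=0$ is $2\pi(k\mp d)>0$, by Proposition \ref{prop:barrier}(ii). And it vanishes
identically if $\kappa(\ep)\ge k$.
\end{proof}

We can now prove the main result.

\begin{teor}\label{th:main}
For any irrational $\alpha$ and any monotone family of degree $d$, the set
$\{\ep\in\mI\,|\;\kappa(\ep)=|d|\}$ is open and dense in $\mI$.
\end{teor}
\begin{proof}
The set is open, since $\kappa$ is upper semicontinuous, takes integer values,
and satisfies $\kappa\ge|d|$. Let us assume for contradiction that $\kappa>|d|$
on a nonempty open interval, and choose a point $e$ at which $\kappa$ attains its
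minimum $k$ on that interval. We take $y_0$, $D$ and $\phi$ from Proposition
\ref{prop:phi}, with $D$ so small that $D\cap\R$ lies in the interval and
\eqref{eq:bounds} holds for $B=A_\ep$ and all $\ep\in D^+$. Then,
\begin{equation}\label{eq:vanish}
 \phi=0\quad\text{on $D\cap\R$}\,.
\end{equation}
For $\ep\in D^+$ and $y\in\{0,y_0\}$, we represent by $P_\ep(\theta+iy)$ the
projector of $A_\ep(\cdot+iy)$ at $\theta$, and we write
$\langle f\rangle_y:=\int_\T f(\theta+iy)\,d\theta$. We say that a matrix map
$W_\ep(z)$ is {\em admissible\/} if it is $1$-periodic in $z$, holomorphic near
$\overline D\times\{|\im z|\le y_0\}$, and real for real $(\ep,z)$. In this case
we define the holomorphic function
\[
 F_W(\ep):=\langle\tr(P_\ep W_\ep)\rangle_0-\langle\tr(P_\ep W_\ep)\rangle_{y_0}\,,
 \qquad\ep\in D^+.
\]

{\em Step 1: $F_W\in\mR(D)$ for any admissible $W$.} If $W=f\,I$ for a scalar
$f$, then $\tr(P_\ep W_\ep)=f$, and $F_W=0$ by Cauchy's theorem. So we can assume
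that $\tr W=0$. We fix $e'\in D\cap\R$, call $A_{\ep,s}:=A_\ep\exp(s\,W_\ep)$,
and define
\[
 \Phi(\ep,s):=L(A_{\ep,s})-L(A_{\ep,s}(\cdot+iy_0))+2\pi k\,y_0\,.
\]
By Proposition \ref{prop:robust}, if $(\ep,s)$ is close to $(e',0)$, then
$A_{\ep,s}(\cdot+iy_0)$ is hyperbolic and the convex map
$y\mapsto L(A_{\ep,s}(\cdot+iy))$ has slope $2\pi k$ at $y_0$. As in
\eqref{eq:phi}, this yields $\Phi\ge0$. Propositions \ref{prop:barrier}(i) and
\ref{prop:robust}(ii) show that $\Phi$ is pluriharmonic on a set
$\mV(e',\rho,K)$, with $2\,\partial_s\Phi(\ep,0)=F_W(\ep)$. Since
$\Phi(\cdot,0)=\phi$, \eqref{eq:vanish} allows us to apply Proposition
\ref{prop:schwarz}: $\re F_W(\ep)\to0$ as $\ep\to e'$.
\smallskip\par
Now we define $\chi_\ep:=\tr(P_\ep X_\ep)$ and, using Proposition
\ref{prop:robust}(ii),
\[
 g(\ep):=\langle\chi_\ep\rangle_0=2\,\partial_\ep L(\ep,0)\,,\qquad
 h(\ep):=\langle\chi_\ep\rangle_{y_0}=2\,\partial_\ep L(\ep,y_0)\,.
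\]
The function $h$ is holomorphic on $D$. Since $g-h=F_X\in\mR(D)$, the function
$g$ extends holomorphically from $D^+$ to $D$.
\smallskip\par
{\em Step 2: $g^2-h^2\in\mR(D)$.} We omit the subindex $\ep$. For $n\ge1$, let
\[
 Y_n(z):=A^{(n)}(z)^{-1}\,X(z+n\alpha)\,A^{(n)}(z)\qquad\text{and}\qquad
 W_n:=Y_n\,X\,.
\]
Each $W_n$ is admissible. On the lines $\im z=0$ and $\im z=y_0$, the invariance
of $P$ gives $\tr(P(z)\,Y_n(z))=\chi(z+n\alpha)$. Since $P$ has rank one,
$P\,Y_nP=\tr(P\,Y_n)\,P$. We insert $I=P+(I-P)$ between $Y_n$ and $X$ to get
\begin{equation}\label{eq:key}
 \tr(P\,W_n)(z)=\chi(z+n\alpha)\,\chi(z)+r_n(z)\,,\qquad
 r_n:=\tr\big(P\,Y_n\,(I-P)\,X\big)\,.
\end{equation}
According to \eqref{eq:adj}, $|r_n|\le2\,(\sup\|X\|)^2\,\|A^{(n)}(I-P)\|^2$. We
apply \eqref{eq:bounds} on $\im z=0$ and Proposition \ref{prop:phi}(i) on
$\im z=y_0$. They show that $r_n\to0$ uniformly on both lines for each fixed
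$\ep\in D^+$, and that
\[
 |F_{W_n}(\ep)|\le C\,(\im\ep)^{-3}\qquad\text{for $\ep\in D^+$},
\]
with $C$ independent of $n$. The means $(1/N)\sum_{n=1}^NF_{W_n}$ satisfy the
same bound, and they belong to $\mR(D)$ by Step 1. Since $\alpha$ is irrational,
$(1/N)\sum_{n=1}^N\chi(z+n\alpha)$ converges to $\langle\chi\rangle_y$ uniformly
on the line $\im z=y$, for $y\in\{0,y_0\}$. So, by \eqref{eq:key}, the means
converge pointwise on $D^+$ to $g^2-h^2$. Proposition \ref{prop:normal} completes
this step.
\smallskip\par
{\em Step 3: the contradiction.} Since $g-h\in\mR(D)$, we can write
$g(e)=\tau-i\beta_0$ and $h(e)=\tau-i\beta_1$ with $\tau,\beta_0,\beta_1\in\R$.
The definitions of $g$ and $h$, the continuity of $L$, and \eqref{eq:sym} give,
as $\eta\to0^+$,
\[
\begin{split}
 L(e\pm i\eta,0)&=L(e,0)+\beta_0\,\eta+o(\eta)\,,\\
 L(e\pm i\eta,y_0)&=L(e,y_0)\pm\beta_1\,\eta+o(\eta)\,.
\end{split}
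\]
Hence $\phi(e\pm i\eta)=(\beta_0\mp\beta_1)\,\eta+o(\eta)$. On each of the two
halves of $D\setminus\R$, the map $\phi$ is harmonic and strictly positive, and
it vanishes on the diameter. So Hopf's lemma ensures that $\beta_0-\beta_1>0$ and
$\beta_0+\beta_1>0$. Therefore,
\[
 \re\big(g(e)^2-h(e)^2\big)=\beta_1^2-\beta_0^2<0\,,
\]
which contradicts Step 2.
\end{proof}

\begin{teor}\label{th:cantor}
Assume that the monotone family has degree $0$. Then,
\begin{itemize}[leftmargin=20pt]
\item[\rm(i)] $L(\ep,0)=0$ for all $\ep\in\inte\Sigma$.
\item[\rm(ii)] $\Sigma$ has no isolated points.
\end{itemize}
In particular, the hyperbolic parameters are open and dense in
$\{\ep\in\mI\,|\;L(\ep,0)>0\}$, and each point of $\Sigma$ with positive exponent
has a neighborhood in $\Sigma$ which is a Cantor set.
\end{teor}
\begin{proof}
(i) Otherwise, by continuity, $\Sigma$ contains an open interval on which the
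exponent is positive. Theorem \ref{th:main} provides a point $\ep$ in it with
$\kappa(\ep)=0$. By Theorem \ref{th:avila}(i) and \eqref{eq:sym}, $L(\ep,\cdot)$
is constant near $0$. So $A_\ep$ is hyperbolic, by Theorem \ref{th:avila}(ii),
which is impossible.
\smallskip\par
(ii) Let $e$ be isolated in $\Sigma$. By Propositions \ref{prop:barrier}(i) and
\ref{prop:robust}(ii), the continuous map $L(\cdot,0)$ is harmonic and positive
on a punctured disk around $e$, and hence on the whole disk. As in (i),
$e\in\Sigma$ forces $\kappa(e)>0$. Then the map $\phi$ of Proposition
\ref{prop:phi} is harmonic and nonnegative near $e$, vanishes at $e$, and is
positive off the real axis. This contradicts the minimum principle.
\end{proof}

\begin{notas}
1.~Let $R_\ep$ be the rotation of angle $\ep$. The family $B\,R_\ep$ is monotone
for any analytic $B\colon\T\to\SL(2,\R)$. So, by Theorem \ref{th:main}, there are
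arbitrarily small constant rotations which bring the acceleration of $B$ down to
the absolute value of its degree. That this value should be a lower bound was
pointed out in \cite{avil}; on the cocycles of minimal acceleration, see Xia and
Xu \cite{xixu}.
\par
2.~Theorem \ref{th:cantor}(i) fails if $d\ne0$. Herman's family
$R_{2\pi\theta+\ep}\diag(2,1/2)$ is monotone, is never hyperbolic, and has
positive exponent for all $\ep\in\R$: see \cite{herm}.
\end{notas}

\subsection{The results for a family of Riccati equations}
Let $\wt$ be the flow on $\T^2$ of Section \ref{sec:intro}, and let $H$ and
$\Gamma$ be analytic maps from $\T^2$ to the real symmetric $2\times2$ matrices.
We consider the linear Hamiltonian systems
\begin{equation}\label{eq:ham}
 \xi'=J\,\big(H(\wt)+\ep\,\Gamma(\wt)\big)\,\xi\,,\qquad\w\in\T^2,
\end{equation}
where $J:=\lsm0&-1\\1&0\rsm$. The quotient $x=\xi_1/\xi_2$ solves
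\begin{equation}\label{eq:ric}
 x'=p(\wt,x)-\ep\,q(\wt,x)\,,
\end{equation}
with $p:=-(H_{11}x^2+2H_{12}x+H_{22})$ and
$q:=\Gamma_{11}x^2+2\Gamma_{12}x+\Gamma_{22}$. We assume Atkinson's condition:
$\Gamma$ is positive semidefinite and, for $\ep=0$ and any $\w$, no nonzero
solution satisfies $\Gamma(\wt)\,\xi(t)\equiv0$. It holds for Dirac systems,
where $\Gamma=I$. It also holds for \eqref{eq:intro}, where $\xi=(\psi',\psi)$,
$H=\diag(1,-V)$ and $\Gamma=\diag(0,1)$.

\begin{teor}\label{th:ric}
Let $\Lambda(\ep)$ be the Lyapunov exponent of \eqref{eq:ham}, and let $\Sigma$
be the set of the $\ep\in\R$ for which \eqref{eq:ham} has no exponential
dichotomy over $\T^2$; i.e., for which \eqref{eq:ric} has no attractor-repeller
pair of hyperbolic copies of the base on the projective line. Then $\Lambda$
vanishes on $\inte\Sigma$, and $\Sigma$ has no isolated points. In particular,
$\Sigma$ is a Cantor set near each of its points with $\Lambda>0$.
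\end{teor}
\begin{proof}
Let $M_\ep(t,\w)$ be the fundamental matrix with $M_\ep(0,\w)=I$. The return map
to the circle $\{0\}\times\T$ gives the analytic family
$A_\ep(\theta):=M_\ep(1/\nu_1,(0,\theta))$ over the rotation by
$\alpha=\nu_2/\nu_1$. Its degree is $0$, since $t$ provides a homotopy to $I$.
Clearly $\Lambda(\ep)=\nu_1L(\ep,0)$, and $A_\ep$ is hyperbolic if and only if
\eqref{eq:ham} has exponential dichotomy. We take $\xi_0\in\R^2$, $\w=(0,\theta)$
and $\xi(t):=M_\ep(t,\w)\,\xi_0$. The formula of variation of constants yields
\[
 \det\big(\xi_0,X_\ep(\theta)\,\xi_0\big)
 =\int_0^{1/\nu_1}\xi(t)^T\,\Gamma(\wt)\,\xi(t)\,dt\ge0\,.
\]
If the integral vanishes, then $\Gamma(\wt)\,\xi(t)=0$ on an interval, and on
$\R$ by analyticity. So $\xi$ also solves the system for $\ep=0$, and hence
$\xi_0=0$. Thus the family is monotone, and Theorem \ref{th:cantor} applies.
\end{proof}

\section{Applications to Schr\"odinger, Jacobi and CMV operators}\label{sec:appl}
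We begin with the problem posed in Section \ref{sec:intro}. In the periodic case,
point (ii) of the next result goes back to Borg \cite{borg} and Hochstadt
\cite{hoch}. Its deduction from the vanishing of the exponent on the spectrum is
classical (see Craig \cite{crai}); what is new is that this vanishing need not be
assumed.

\begin{teor}\label{th:schr}
Let $V\colon\T^2\to\R$ be analytic, let $\nu_2/\nu_1$ be irrational, and let
$\Sigma$ be the spectrum of $-d^2/dt^2+V(\wt)$ on $L^2(\R)$. Then,
\begin{itemize}[leftmargin=20pt]
\item[\rm(i)] $\Sigma$ is a Cantor set near each of its points with positive
Lyapunov exponent.
\item[\rm(ii)] If $\Sigma$ has exactly $n<\infty$ bounded gaps, then
$t\mapsto V(\wt)$ solves a stationary KdV equation: there are bounded smooth maps
$f_0=1,f_1,\ldots,f_n,f_{n+1}=0$ with
\begin{equation}\label{eq:kdv}
 4f_{j+1}'=-f_j'''+4\,Vf_j'+2\,V'f_j\qquad\text{for $j=0,\ldots,n$}\,.
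\end{equation}
In particular, $V$ is constant if $\Sigma$ is a half-line.
\item[\rm(iii)] If $V$ is a nonconstant trigonometric polynomial, then $\Sigma$
has infinitely many gaps.
\end{itemize}
\end{teor}
\begin{proof}
(i) By \cite{john}, $\Sigma$ is, for every $\w$, the set of Theorem \ref{th:ric}.
\smallskip\par
(ii) By Theorem \ref{th:ric},
$\Sigma=[E_0,\infty)\setminus\bigcup_{j=1}^n(E_j^-,E_j^+)$ is a union of
nondegenerate intervals on which the exponent vanishes. Let $G(\w,\ep)$ be the
value at $(0,0)$ of the kernel of the resolvent. It is a Herglotz function of
$\ep$, continuous in $\w$ for $\ep\notin\Sigma$, positive on $(-\infty,E_0)$,
real and increasing on each gap, and asymptotic to $1/(2\sqrt{-\ep})$ as
$\ep\to-\infty$. Kotani's theorem \cite{kota} states that, for almost every $\w$,
$\re G(\w,\ep+i0)=0$ at almost every $\ep$ with zero exponent. Hence the
exponential representation of Herglotz functions gives
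\[
 G(\w,\ep)=\frac1{2\sqrt{E_0-\ep}}\;\prod_{j=1}^n
 \frac{\mu_j(\w)-\ep}{\sqrt{(E_j^--\ep)(E_j^+-\ep)}}\,,\qquad
 \mu_j(\w)\in[E_j^-,E_j^+]\,,
\]
for almost every $\w$, and for all $\w$ by continuity. The map
$t\mapsto G(\wt,\ep)$ is a product of two solutions of $\psi''=(V-\ep)\,\psi$,
and so it solves $G'''=4(V-\ep)\,G'+2V'G$. The same is then true of
$\prod_j(\ep-\mu_j(\wt))=:\sum_{j=0}^nf_j(t)\,\ep^{n-j}$, and we get
\eqref{eq:kdv} by comparing the powers of $\ep$. For $n=0$ it reads $V'=0$.
\smallskip\par
(iii) The map $V(\wt)$ is a finite sum of exponentials, whose term of highest
frequency is $b\,e^{i\lambda t}$ with $\lambda>0$ and $b\ne0$. Assume that
\eqref{eq:kdv} holds, and that $f_j$ is a finite sum of exponentials with highest
term $b_j\,e^{ij\lambda t}$, $b_j\ne0$, as happens for $j=0$. Then $4f_{j+1}'$ is
such a sum, with highest term $(4j+2)\,i\lambda\,b\,b_j\,e^{i(j+1)\lambda t}$.
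Since $f_{j+1}$ is bounded, it has the same property as $f_j$. By induction
$f_{n+1}\ne0$, a contradiction.
\end{proof}

Now we turn to difference operators. Given analytic maps $a\colon\T\to(0,\infty)$
and $v\colon\T\to\R$, the Jacobi operator acts on $\ell^2(\Z)$ by
\begin{equation}\label{eq:jacobi}
 \psi_n\mapsto a(\theta+n\alpha)\,\psi_{n+1}+a(\theta+(n-1)\alpha)\,\psi_{n-1}
 +v(\theta+n\alpha)\,\psi_n\,.
\end{equation}
Given a real analytic map $f\colon\T\to\C$ with $|f|<1$, we also consider the
two-sided CMV operator with Verblunsky coefficients $f(\theta+n\alpha)$. Their
spectra are formed, respectively, by the points $\ep$ and $e^{i\ep}$, with
$\ep\in\R$, for which the cocycles
\[
 T_\ep:=\frac1a\begin{bmatrix}0&a^2\\-1&\ep-v\end{bmatrix}\quad\text{and}\quad
 Z_\ep:=\frac1{\sqrt{1-|f|^2}}\begin{bmatrix}1&-\bar f\\-f&1\end{bmatrix}
 \begin{bmatrix}e^{i\ep/2}&0\\0&e^{-i\ep/2}\end{bmatrix}
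\]
are not hyperbolic: see \cite{marx} and \cite{dfly}. The case $a\equiv1$ of the
next result is proved in \cite{gjy3}.

\begin{teor}\label{th:jacobi}
For any irrational $\alpha$, the spectrum of each of these operators is a Cantor
set near each of its points with positive Lyapunov exponent.
\end{teor}
\begin{proof}
We take $A_\ep:=T_\ep^{(2)}$ over the rotation by $2\alpha$. Its degree is $0$
and its exponent is twice that of $T_\ep$. By uniqueness of the projector, it is
hyperbolic if and only if $T_\ep$ is, with the same projector. Since
$\det(\xi,T_\ep^{-1}\partial_\ep T_\ep\,\xi)=\xi_2^2$, we get
$\det(\xi,X_\ep\,\xi)=\xi_2^2+(T_\ep\,\xi)_2^2$, which is positive for
$\xi\ne0$. In the CMV case, a constant conjugation takes $Z_\ep$ to a monotone
family $B\,R_{\ep/2}$. Its degree is $0$, as we see by deforming $f$ to $0$.
Theorem \ref{th:cantor} applies in both cases.
\end{proof}

Our last result gives information where the exponent vanishes. Recall that the
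density of states measure $\mathcal N$ of \eqref{eq:jacobi} with $a\equiv1$ is a
probability measure without atoms whose support is the spectrum. The Thouless
formula identifies it with the Riesz measure $\Delta L(T_\ep)/(2\pi)$: see
\cite{avsi}.

\begin{teor}\label{th:trig}
Let $a\equiv1$, let $v=\sum_{|j|\le m}v_j\,e^{2\pi ij\theta}$ be real, with
$m\ge1$ and $v_m\ne0$, and let $\alpha$ be irrational. Then the spectrum $\Sigma$
of \eqref{eq:jacobi} satisfies $\mathcal N(\inte\Sigma)\le1-1/m$. In particular,
the boundary of $\Sigma$ is uncountable.
\end{teor}
\begin{proof}
For $\ep\in\C$ and $y\in\R$, we define
\[
 \ell(\ep,y):=L(T_\ep(\cdot+iy))\qquad\text{and}\qquad
 w(\ep):=\inf_{y\in\R}\big(\ell(\ep,y)-2\pi y\big)\,.
\]
Since $\ell\ge0$, Herman's bound $\ell(\ep,y)\ge2\pi m\,y+\log|v_m|$ (see
\cite{herm}) shows that $w$ is bounded from below. The map
$(\ep,z)\mapsto\ell(\ep,\im z)$ is plurisubharmonic, as the decreasing limit of
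$2^{-n}\int_\T\log\|T_\ep^{(2^n)}(\theta+z)\|\,d\theta$. Kiselman's minimum
principle \cite{kise} states that the infimum over $z$ of a plurisubharmonic
function on $\C^2$ which does not depend on $\re z$ is subharmonic. So $w$ is
subharmonic on $\C$. Choosing $y$ with $e^{2\pi my}=|\ep|$, we get
$w(\ep)\le(1-1/m)\log|\ep|+C$ for $|\ep|\ge1$. Hence $\Delta w/(2\pi)$ has total
mass at most $1-1/m$. It is therefore enough to check that
$\Delta w\ge\Delta\ell(\cdot,0)$ on a small disk $D$ centered at any given point
of $\inte\Sigma$.

Let us take $\ep\in D\setminus\R$. By Proposition \ref{prop:barrier} for
$A_\ep=T_\ep^{(2)}$, the map $\ell(\ep,\cdot)$ is constant and positive near $0$.
Let $[0,y_1(\ep)]$ be the largest interval of this form on which it is constant,
which is bounded by Herman's bound. Theorem \ref{th:avila}(i) yields
\begin{equation}\label{eq:w}
 w(\ep)-\ell(\ep,0)=-2\pi\,y_1(\ep)\,.
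\end{equation}
By Theorem \ref{th:avila}(ii) and Proposition \ref{prop:robust}(i), the projector
$P_\ep(z)$ of $T_\ep$ is holomorphic on a strip $-\delta<\im z<y_1(\ep)$. It has
no holomorphic extension to a higher strip. Indeed, such an extension would still
be an invariant rank one projector. Its range, a holomorphic line bundle over an
annulus, would have a holomorphic section without zeros, with a holomorphic
multiplier $\mu$ without zeros. Then $\int_\T\log|\mu(\theta+iy)|\,d\theta$ would
be affine in $y$, and hence constant. Its absolute value is $\ell(\ep,y)$, which
contradicts the definition of $y_1(\ep)$. So, by the Cauchy--Hadamard formula,
\begin{equation}\label{eq:had}
 -2\pi\,y_1(\ep)=\limsup_{j\to\infty}\frac1j\log\|c_j(\ep)\|\qquad\text{for}\quad
 c_j(\ep):=\int_\T P_\ep(\theta)\,e^{2\pi ij\theta}\,d\theta\,.
\end{equation}

By Theorem \ref{th:cantor}(i), the exponent vanishes on $D\cap\R$. Hence
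Proposition \ref{prop:schwarz} applies at each point of $D\cap\R$ to
$\Phi(\ep,s):=L(A_\ep\exp(sW))\ge0$, for any real analytic $W(\theta)$ with zero
trace. It shows that $\int_\T\tr(P_\ep W)\,d\theta$ belongs to $\mR(D)$. Since
$\tr P_\ep=1$, the same is true of the entries of
$\int_\T P_\ep\cos(2\pi j\theta)\,d\theta$ and
$\int_\T P_\ep\sin(2\pi j\theta)\,d\theta$ for $j\ge1$. As $P_{\bar\ep}$ is the
conjugate of $P_\ep$, we conclude that $c_j$ extends holomorphically from $D^+$
to $D$, and that the extension is $-c_j$ on the lower half of $D$. By
\eqref{eq:bounds} and Proposition \ref{prop:normal}, these extensions are locally
bounded, uniformly in $j$.

Thus the maps $(1/j)\log\|c_j\|$ extend to subharmonic functions on $D$ which are
locally uniformly bounded from above. The upper limit of such a sequence agrees
almost everywhere with a subharmonic function: see \cite[Section 3.4]{rans}. By
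\eqref{eq:w} and \eqref{eq:had}, $\Delta(w-\ell(\cdot,0))\ge0$ on $D$, as
required. Finally, the boundary of $\Sigma$ has measure at least $1/m$, and
$\mathcal N$ has no atoms.
\end{proof}

For $m=1$, the bound says that $\inte\Sigma$ is empty, which is the theorem of
\cite{avji}. For $m\ge2$, it holds for all couplings and all irrational
frequencies, but it does not exclude intervals of spectrum with zero exponent.

\end{document}
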